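\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{remark}[thm]{Remark}
\def\R{\mathbb R}\def\T{\mathbb T}\def\eps{\epsilon}\def\pt{\partial}
\def\cS{\mathcal S}\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cE{\mathcal E}
\def\jv{\langle v\rangle}\def\re{\operatorname{Re}}

\begin{document}
\title{Compressible Euler Limit of the Inelastic Boltzmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We derive the compressible Euler equations of granular flow from the Boltzmann equation for inelastic hard spheres on $\T^3$. Let $\eps$ be the Knudsen number and $e$ the restitution coefficient. For a freely cooling gas with $1-e^2=\gamma\eps$, the limit is the Euler system with Haff's cooling term. The initial datum is any smooth, rapidly decreasing distribution with positive density. For a gas heated by white noise, $e$ can be kept fixed near $1$, and the limit is the barotropic Euler system with pressure proportional to $\rho^{1/3}$. Convergence holds at the rate $\eps+e^{-ct/\eps}$ as long as the fluid solution is smooth. The proof uses a spectral analysis of the linearized operator in place of the H-theorem.
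\end{abstract}

\tableofcontents

\section{Introduction}

A dilute granular gas consists of grains that lose kinetic energy when they collide. In the hyperbolic scaling, its distribution function $f_\eps(t,x,v)$, with $x\in\T^3$ and $v\in\R^3$, solves
\begin{equation}\label{B}
\pt_tf_\eps+v\cdot\nabla_xf_\eps=\frac1\eps\big(Q_e(f_\eps,f_\eps)+\sigma\Delta_vf_\eps\big),\qquad f_\eps(0)=f_0 .
\end{equation}
Here $\eps$ is the Knudsen number, $e\in[0,1]$ is the restitution coefficient, and $\sigma\ge0$ is the strength of a random forcing. The symmetric collision operator is defined by
\[
\int Q_e(f,g)\psi\,dv=\frac12\iint f(v)g(v_*)|w|\int_{\mathbb S^2}\big[\psi(v')+\psi(v'_*)-\psi(v)-\psi(v_*)\big]\frac{d\omega}{4\pi}\,dv\,dv_*,
\]
where
\[
w=v_*-v,\qquad v'-v=v_*-v'_*=\frac\beta2(w+|w|\omega),\qquad\beta=\frac{1+e}2 .
\]
It conserves mass and momentum, while
\begin{equation}\label{loss}
\int Q_e(f,g)|v|^2dv=-\frac{1-e^2}8\iint f(v)g(v_*)|w|^3dv\,dv_* .
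\end{equation}
For $e<1$, Boltzmann's H-theorem fails, and the steady and self-similar states have non-Gaussian tails \cite{BGP,GPV}.

For fixed $\eps$, the homogeneous problem is well understood when $e$ is close to $1$. Mischler and Mouhot proved the uniqueness and stability of the cooling profile \cite{MM1} and of the heated steady state \cite{MM2}. For the heated gas, Tristani \cite{Tr} proved stability on the torus, and Rey \cite{Rey} studied the small eigenvalues of the linearized operator.

Compressible fluid equations for granular gases have been in use since Haff \cite{Haff}. Formal derivations are given in \cite{SG,To}, and in \cite{NETP} for the heated gas. The hyperbolic limit is singled out as a fundamental question in the survey \cite{CHMR}. The closest rigorous results are the following. Jabin and Rey \cite{JR} obtained the pressureless Euler system in one dimension. Alonso, Lods and Tristani \cite{ALT} obtained an incompressible Navier-Stokes-Fourier system as a weak limit. They assume $1-e=\lambda_0\eps^2+o(\eps^2)$ with $\lambda_0$ small, and data within a small multiple of $\eps$ of the homogeneous cooling state.

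For elastic collisions, on the other hand, the Euler limit is classical. It was proved by spectral methods for small analytic data \cite{Ni,UA}, and by Hilbert expansion for smooth Euler flows \cite{Ca,La}. To our knowledge, no compressible system with pressure has been derived from \eqref{B} with $e<1$.

In this paper we give such a derivation in two regimes:
\begin{itemize}
\item[(F)] \emph{free cooling:} $\sigma=0$ and $1-e^2=\gamma\eps$, where $\gamma\ge0$ is any fixed number;
\item[(H)] \emph{heated gas:} $\sigma>0$ and $e<1$ are both independent of $\eps$.
\end{itemize}

We use the following results of \cite{MM2}. There is $e_*<1$ such that, for $e\in[e_*,1)$ and $\sigma>0$, the equation $Q_e(G,G)+\sigma\Delta G=0$ has a unique nonnegative solution of unit mass and zero momentum. This solution is radial, and changing $\sigma$ only dilates it. Let $\sigma_e$ be the value for which $\int G|v|^2dv=3$, and denote the corresponding solution by $G_e$. The $G_e$ have uniformly bounded Sobolev norms and moments of all orders, and they tend in $L^1$ to $M=(2\pi)^{-3/2}e^{-|v|^2/2}$ as $e\to1$. By interpolation and \eqref{loss},
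\begin{equation}\label{Ge}
\{G_e\}\text{ is bounded in }\cS,\qquad G_e\to M\text{ in }\cS,\qquad\sigma_e\asymp1-e,
\end{equation}
where $\cS=\cS(\R^3_v)$ is the Schwartz space. We set $G_1=M$ and $\sigma_1=0$.

To treat both regimes together, put
\[
\begin{array}{lllll}
\text{in (F):}&Q=Q_1,&G=M,&\Psi f=\int(1,v,|v|^2)f\,dv,&p=(\rho,u,T),\\[1mm]
\text{in (H):}&Q=Q_e,&G=G_e,&\Psi f=\int(1,v)f\,dv,&p=(\rho,u),
\end{array}
\]
and in (H) let $T=(\sigma/(\sigma_e\rho))^{2/3}$. With $\Gamma=(Q_e-Q)/\eps$, equation \eqref{B} reads
\begin{equation}\label{B2}
\eps(\pt_t+v\cdot\nabla_x)f_\eps=Q(f_\eps,f_\eps)+\sigma\Delta_vf_\eps+\eps\Gamma(f_\eps,f_\eps).
\end{equation}
The first two terms on the right are annihilated by $\Psi$. Their sum vanishes on the local equilibria
\[
F_p(v)=\rho T^{-3/2}G\big((v-u)/\sqrt T\big).
\]
The formal limit is therefore $\Psi[(\pt_t+v\cdot\nabla_x)F_p-\Gamma(F_p,F_p)]=0$. Since $\iint M(v)M(v_*)|w|^3=32/\sqrt\pi$, in (F) this is the granular Euler system
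\begin{equation}\label{EF}
\left\{\begin{aligned}
&\pt_t\rho+\nabla_x\cdot(\rho u)=0,\\
&\pt_t(\rho u)+\nabla_x\cdot(\rho u\otimes u)+\nabla_x(\rho T)=0,\\
&\pt_tT+u\cdot\nabla_xT+\frac23T\nabla_x\cdot u=-\frac{4\gamma}{3\sqrt\pi}\rho T^{3/2}.
\end{aligned}\right.
\end{equation}
In (H) it is the barotropic system
\begin{equation}\label{EH}
\pt_t\rho+\nabla_x\cdot(\rho u)=0,\qquad
\pt_t(\rho u)+\nabla_x\cdot(\rho u\otimes u)+(\sigma/\sigma_e)^{2/3}\nabla_x\rho^{1/3}=0 .
\end{equation}

We take $f_0$ independent of $\eps$, with
\begin{equation}\label{data}
0\le f_0\in C^\infty(\T^3;\cS),\qquad\min_x\int f_0\,dv>0,
\end{equation}
and we define $p_0(x)$ by $\Psi F_{p_0}=\Psi f_0$. The initial layer is governed by the homogeneous problem
\begin{equation}\label{hom}
\pt_\tau g=Q(g,g)+\sigma\Delta_vg,\qquad g(0)=f_0(x,\cdot).
\end{equation}
We say that $f_0$ \emph{relaxes} if, for each $x$, \eqref{hom} has a nonnegative global solution which, in every $L^1(\jv^kdv)$, is continuous in $\tau$ and tends to $F_{p_0(x)}$. In (F), problem \eqref{hom} is the elastic hard sphere equation. Every datum \eqref{data} then relaxes, because all moments stay bounded \cite{El} and the solution converges in $L^1$ to its Maxwellian \cite{Mo}.

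\medskip\noindent\textbf{Notations:} We write $\jv=(1+|v|^2)^{1/2}$ and $L^1_k=L^1(\jv^kdv)$. For a space $E$ of functions of $x$ or of $(t,x)$, the space $L^1_kE$ has the norm $\int\|h(\cdot,v)\|_E\jv^kdv$. The positive constants $c,C$ never depend on $\eps$.

\medskip
Our main results are the following.

\begin{thm}\label{thmF}
Consider regime (F), and let $f_0$ satisfy \eqref{data}. Let $p=(\rho,u,T)$ be a smooth solution of \eqref{EF} on $[0,t_1]\times\T^3$ with $\rho,T>0$ and $p(0)=p_0$. Fix an integer $N\ge2$ and any sufficiently large $k$. Then for all small $\eps$, problem \eqref{B} has a unique solution
\[
f_\eps\in C([0,t_1];L^1_kH^N_x)\cap L^1(0,t_1;L^1_{k+1}H^N_x).
\]
It is nonnegative and satisfies
\begin{equation}\label{rate}
\|f_\eps(t)-F_{p(t)}\|_{L^1_kH^N_x}\le C\big(\eps+e^{-ct/\eps}\big),\qquad0\le t\le t_1 .
\end{equation}
If $f_0=F_{p_0}$, the term $e^{-ct/\eps}$ can be dropped.
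\end{thm}

\begin{thm}\label{thmH}
There is an absolute constant $e_0<1$ with the following property. Consider regime (H) with any $e\in(e_0,1)$ and $\sigma>0$. Let $f_0$ satisfy \eqref{data} and relax; for instance, $f_0=F_{p_0}$ with arbitrary smooth $\rho_0>0$ and $u_0$. Let $p=(\rho,u)$ be a smooth solution of \eqref{EH} on $[0,t_1]\times\T^3$ with $\rho>0$ and $p(0)=p_0$. Then all the conclusions of Theorem \ref{thmF} hold.
\end{thm}

\begin{remark}
No smallness of the data, of $\gamma$ or of $t_1$ is required. The time $t_1$ may be arbitrarily close to the first singularity of the fluid solution; see \cite{FMAL} for the density singularities of \eqref{EF}. We make no claim beyond that time, for $e\le e_0$ in (H), or for free cooling at fixed $e$.
\end{remark}

\begin{remark}
Our starting point is the spectral method of Li, Yang and Zhong \cite{LYZ} for the diffusion limit of the Vlasov-Poisson-Boltzmann system, which builds on \cite{EP,BU}. At a small rescaled frequency $\xi$, the fluid modes are damped at the rate $|\xi|^2$, and their projections are within $O(|\xi|)$ of macroscopic ones. All other modes have a spectral gap. A microscopic source therefore excites the fluid modes only with a factor $|\xi|$. In \cite{LYZ} this gain absorbs a singular nonlinear term near a constant equilibrium.

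Here the same gain absorbs the error made by freezing a \emph{large, nonconstant} equilibrium on cells of size $\sqrt\eps$. We express it as a resolvent inequality (Theorem \ref{key}), which replaces the entropy estimate. This is essential in (H), where treating the inelasticity as a perturbation would cost a factor $\exp(C(1-e)t/\eps)$.

Localization at the square root scale is the device behind the sharp G\aa rding inequality, see \cite{LN}. The damping condition is the kinetic analogue of the one in \cite{MP}. The splitting in polynomially weighted spaces follows \cite{Mo,GMM}, and the expansion with an initial layer follows \cite{Ca,La}.
\end{remark}

Section \ref{s2} contains the spectral analysis and the resolvent inequality. Section \ref{s3} proves the linear stability of a varying local equilibrium. In Section \ref{s4} we construct an approximate solution and prove both theorems.

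\section{Spectrum analysis}\label{s2}

Write $2Q_e(F,h)=K_Fh-\nu_Fh$, where
\[
\nu_F(v)=\int|v-v_*|F(v_*)dv_*,\qquad K_Fh(y)=\int\kappa_F(v,y)h(v)dv,\qquad\kappa_F=\kappa_F^+-\kappa_F^- .
\]
Here $\kappa_F^-(v,y)=|v-y|F(y)$, and $\kappa^+_F$ comes from the terms $\psi(v')+\psi(v'_*)$. Given $k\ge1$ and $R_0\ge1$, set
\[
m(v)=(R_0^2+|v|^2)^{k/2},\qquad X=L^1(m\,dv),\qquad Y=L^1(\jv m\,dv).
\]
These are $L^1_k$ and $L^1_{k+1}$ with equivalent norms. Their $E$-valued versions are denoted by $X(E)$ and $Y(E)$.

\begin{lem}\label{kernel}
The following bounds are uniform in $e\in[0,1]$.
\begin{enumerate}
\item[(1)] $\displaystyle\int(\kappa^+_{|F|}+\kappa^-_{|F|})(v,y)m(y)dy\le\Big(\frac5k\|F\|_{L^1}\jv+C\|F\|_{L^1_{k+1}}\Big)m(v)$.
\item[(2)] For $F$ in a bounded subset of $\cS$, we have $|\nabla_v\kappa_F|+|\pt_e\kappa_F|\le\tilde\kappa_e$, where $\tilde\kappa_e$ is independent of $F$ and $\int\tilde\kappa_e(v,y)m(y)dy\le C\jv^{k+2}$.
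\end{enumerate}
\end{lem}

\begin{proof}
Let $\vartheta$ be the angle between $\omega$ and $w$. Put $q_1=\beta(1+e^{i\vartheta})/2$ and $q_2=1-q_1$. Then
\[
|q_1|^2=\beta^2\cos^2\tfrac\vartheta2,\qquad|q_2|^2=1-\beta(2-\beta)\cos^2\tfrac\vartheta2\ge\sin^2\tfrac\vartheta2 .
\]
The variable $\cos^2(\vartheta/2)$ is uniformly distributed on $[0,1]$, and $\beta(2-\beta)\ge3/4$. Hence the angular mean of $|q_1|^k+|q_2|^k$ is at most $\frac2{k+2}(1+\frac43)\le\frac5k$, and the means of $|q_j|^{-1}$ are bounded.

We have $|v'|\le|q_2||v|+2|v_*|$, so
\[
|w|m(v')\le|q_2|^k|v|^{k+1}+C\jv^k\langle v_*\rangle^{k+1}.
\]
The same holds for $v_*'$ with $q_1$. Integration gives (1).

For $q\in\mathbb C\setminus\{0\}$, let $\mathcal M_q\psi(w)$ be the mean of $\psi$ over the circle $\{(\re q)w+(\operatorname{Im}q)|w|n: n\perp w,\ |n|=1\}$. At fixed $\vartheta$, the vectors $v'-v$ and $v'_*-v$ are uniformly distributed on the circles with $q=q_1$ and $q=q_2$. Averaging over circles of a fixed angular radius is a symmetric operation on $\mathbb S^2$, so the adjoint of $\mathcal M_q$ is $T_q=|q|^{-3}\mathcal M_{1/q}$. Therefore
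\[
\kappa_F^+(v,y)=\sum_{j=1,2}\int_0^\pi(T_{q_j}\Theta)(y-v)\,\frac{\sin\vartheta}2d\vartheta,\qquad\Theta(w)=|w|F(v+w).
\]
Direct differentiation gives the first of the inequalities
\[
|\pt_eT_{q_j}\Theta|\le|q_j|^{-1}T_{q_j}(3|\Theta|+|w||\nabla\Theta|),\qquad|\nabla T_q\Theta|\le4|q|^{-1}T_q|\nabla\Theta| .
\]
The second holds because $T_q$ commutes with $w\cdot\nabla$ and with the three rotation fields. Finally, for $|q|\le1$ and $\phi\ge0$,
\[
\int(T_q\phi)(y-v)m(y)dy\le C\int\phi(w)(\jv+|w|)^kdw .
\]
We apply this with $\phi=\langle w\rangle^2\sup_F(|F|+|\nabla F|)(v+w)$. Together with $|\nabla_v\kappa_F^-|\le|F(y)|$, it gives (2).
\end{proof}

By (1) and Minkowski's inequality, for $E=\mathbb C$ or $E=H^N_x$ with $N\ge2$,
\begin{equation}\label{bil}
\|Q_e(f,g)\|_{X(E)}\le C\big(\|f\|_{X(E)}\|g\|_{Y(E)}+\|f\|_{Y(E)}\|g\|_{X(E)}\big).
\end{equation}
The operator $Q_e$ commutes with translations in $v$, so it obeys the Leibniz rule. By (2), both $Q$ and $\Gamma$ map $\cS\times\cS$ to $\cS$, with bounds independent of $\eps$.

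\begin{lem}\label{split}
Let $F$ range over a bounded subset of $\cS$. Let $\nu_0>0$ and $k\nu_0\ge20\|\sup_F|F|\|_{L^1}$. There are finitely many bounded sets $\Omega_j$ and points $v_j$, independent of $F$ and $e$, with the following property. Set
\[
\ell_j(h)=\int_{\Omega_j}h\,dv,\qquad A_Fh=\sum_j\ell_j(h)\kappa_F(v_j,\cdot).
\]
Then the kernel of $K_F-A_F$ is dominated by a kernel $\bar\kappa_e$, independent of $F$, with $\int\bar\kappa_e(v,y)m(y)dy\le\frac13\nu_0\jv m(v)$.
\end{lem}

\begin{proof}
Lemma \ref{kernel}(1) gives the bound for $v$ outside a large ball. Divide this ball into small cells $\Omega_j\ni v_j$, and use Lemma \ref{kernel}(2) on each cell.
\end{proof}

Whenever $k$, $\nu_0$ and $\sigma$ are given, we choose $R_0$ so large that $\sigma\Delta m\le\nu_0m/8$. The positive semigroup $P_t=e^{t(\sigma\Delta-\nu_0\jv)}$ then satisfies
\begin{equation}\label{Pt}
\frac d{dt}\|P_t\phi\|_X\le-\frac78\nu_0\|P_t\phi\|_Y\qquad(\phi\ge0).
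\end{equation}

For $e\in[e_*,1]$ and $\xi\in\R^3$, we now study
\[
B_e(\xi)=L_e-i\xi\cdot v,\qquad L_eh=2Q_e(G_e,h)+\sigma_e\Delta h,
\]
with domain $\{h\in Y:\sigma_e\Delta h\in X\}$. By \eqref{Ge}, we can fix $\nu_0$ with $\nu_{G_e}\ge\nu_0\jv$. We also fix $k_0\ge4$ such that Lemma \ref{split} applies to $\{G_e\}$ for all $k\ge k_0$. Put $A_e=A_{G_e}$ and $D_e(\xi)=B_e(\xi)-A_e$. By Lemma \ref{kernel}, $A_e\to A_1$ in operator norm as $e\to1$.

\begin{lem}\label{res}
Let $k\ge k_0$ and $\re\lambda\ge-\nu_0/8$.
\begin{enumerate}
\item[(1)] $D_e(\xi)$ generates an exponentially decaying semigroup on $X$, and the operators $(\lambda-D_e(\xi))^{-1}:X\to Y$ are uniformly bounded. Hence $\lambda-B_e(\xi)$ is Fredholm of index zero, and the spectrum of $B_e(\xi)$ in $\re\lambda>-\nu_0/8$ is discrete.
\item[(2)] For $\phi\in X$, $\|(\lambda-D_e(\xi))^{-1}\phi\|_Y\to0$ as $|\lambda|+|\xi|\to\infty$, uniformly in $e$.
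\item[(3)] Let $(e_n,\lambda_n,\xi_n)\to(1,\lambda,\xi)$ with $\re\lambda\ge0$. Let $Z_n\to Z$ in operator norm on $X$, with $Z$ of finite rank. If $\lambda-B_1(\xi)+Z$ is invertible, then so is $\lambda_n-B_{e_n}(\xi_n)+Z_n$ for large $n$, and the inverses converge strongly.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The semigroup $V(t)$ generated by $\sigma_e\Delta-\nu_{G_e}-i\xi\cdot v$ is dominated by $P_t$. By \eqref{Pt},
\[
\int_0^\infty e^{\nu_0t/8}\|V(t)\phi\|_Ydt\le\frac4{3\nu_0}\|\phi\|_X .
\]
Since $\|K_{G_e}-A_e\|_{Y\to X}\le\nu_0/3$, the Dyson series for the semigroup and the Neumann series for the resolvent converge with ratio $4/9$. The remaining claims follow because $A_e$ has finite rank.

(2) By (1), we may take $\phi\in C_c^\infty$. Put $\Lambda=|\lambda|+|\xi|$ and $d(v)=\lambda+i\xi\cdot v$, and let $\delta>0$ be small. Let $\chi$ be a smooth function of $d/(\delta\Lambda)$ that equals $0$ for $|d|\le\delta\Lambda$ and $1$ for $|d|\ge2\delta\Lambda$. The set $\{|d|\le2\delta\Lambda\}\cap\operatorname{supp}\phi$ is empty or lies in a slab of width $O(\delta)$. The function $\psi=\chi\phi/d$ has $C^2$ norm at most $C_\delta/\Lambda$. Thus $\|(\lambda-D_e(\xi))\psi-\phi\|_X\le C\delta+C_\delta/\Lambda$, and (2) follows from (1).

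(3) For $\phi\in C_c^\infty$ we have $D_{e_n}(\xi_n)\phi\to D_1(\xi)\phi$. Moreover $(\lambda-D_1(\xi))C_c^\infty$ is dense in $X$. Hence $(\lambda_n-D_{e_n}(\xi_n))^{-1}$ converges strongly, and its product with $A_{e_n}-Z_n$ on the right converges in norm. We conclude by the factorization
\begin{equation}\label{fac}
\lambda-B+Z=(\lambda-D)\big(I-(\lambda-D)^{-1}(A-Z)\big).\qedhere
\end{equation}
\end{proof}

To each $h$ we associate the moments
\[
U=(n,u,\theta)=\int\Big(1,\ v,\ \frac{|v|^2}3-1\Big)h\,dv .
\]
Define
\[
\Phi_eU=nG_e-u\cdot\nabla G_e-\frac\theta2\nabla\cdot(vG_e),\qquad\mathbf P_eh=\Phi_eU .
\]
The function $\Phi_eU$ has moments $U$, so $\mathbf P_e$ is a projection. The dilates $G^a=a^3G_e(a\,\cdot)$ satisfy $Q_e(G^a,G^a)+\sigma_ea^{-3}\Delta G^a=0$. Differentiating this identity in $v$ and in $a$, we find
\begin{equation}\label{LPhi}
L_e\Phi_eU=-\tfrac32\sigma_ez\,\Delta G_e,\qquad z=\theta+\tfrac23n .
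\end{equation}
So $L_e$ vanishes on the space $N_e$, defined by $N_1=\operatorname{Ran}\Phi_1$ and $N_e=\{\Phi_eU:z=0\}$ for $e<1$. Integration by parts shows that
\begin{equation}\label{flux}
v_1\Phi_eU\ \text{ has moments }\ \big(u_1,\ (n+\theta)\mathbf e_1,\ \tfrac23u_1\big).
\end{equation}

\begin{lem}\label{elastic}
The operator $\mathbf P_1-L_1$ is invertible on $X$. So is $\lambda-B_1(\xi)$ when $\re\lambda\ge0$ and $(\lambda,\xi)\neq(0,0)$.
\end{lem}

\begin{proof}
On $L^2(M^{-1}dv)$, $L_1$ is self-adjoint and nonpositive with kernel $N_1$, and it is a compact perturbation of $-\nu_M$; see \cite{EP}. In that space, a null vector of $\lambda-B_1(\xi)$ lies in $N_1$ and satisfies $(\lambda+i\xi\cdot v)h=0$, so it vanishes. Both operators are therefore invertible on $L^2(M^{-1}dv)$, and their ranges in $X$ are dense. By Lemma \ref{res}(1), they are Fredholm of index zero on $X$, hence invertible.
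\end{proof}

The next lemma is uniform in the two small parameters $1-e$ and $|\xi|$.

\begin{lem}\label{gap}
There are $e_0\in[e_*,1)$ and $d>0$ such that the following holds for $e\in(e_0,1]$ and $k\ge k_0$. If $B_e(\xi)h=\lambda h$ with $h\ne0$ and $\re\lambda\ge-d\min\{|\xi|^2,1\}$, then $\xi=0$, $\lambda=0$ and $h\in N_e$.
\end{lem}

\begin{proof}
It suffices to take $k=k_0$. By rotation we may assume $\xi=s\mathbf e_1$ with $s\ge0$. Suppose that the lemma fails. Then there is a sequence of eigenpairs, whose index we omit, with $e\to1$ and $\re\lambda\ge-o(1)\min\{s^2,1\}$, and with either $s>0$ or $h\notin N_e$. By Lemma \ref{res}(2) and \eqref{fac}, $(\lambda,s)$ is bounded. By Lemmas \ref{res}(3) and \ref{elastic}, $(\lambda,s)\to(0,0)$. Lemma \ref{elastic} also excludes $s=\sigma_e=0$.

Write $h=\Phi_eU+r$ with $\mathbf P_er=0$. Apply $I-\mathbf P_e$ to the eigenvalue equation and use \eqref{LPhi}. This gives
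\[
(\lambda-B_e(\xi)+Z)r=-is(I-\mathbf P_e)v_1\Phi_eU-\tfrac32\sigma_ez(I-\mathbf P_e)\Delta G_e,
\]
where $Z=\mathbf P_e+\mathbf P_eB_e(\xi)$. By \eqref{loss}, $\mathbf P_eB_e(\xi)$ extends to $X$ with norm $O(s+\sigma_e)$, so $Z\to\mathbf P_1$. Also $(I-\mathbf P_e)\Delta G_e\to0$, since $\Delta M\in N_1$. Lemmas \ref{res}(3) and \ref{elastic} now yield, in $X$,
\begin{equation}\label{r}
r=-is(-L_1)^{-1}\Big[\Big(v_1v\cdot u-\frac{|v|^2}3u_1+\frac{|v|^2-5}2v_1\theta\Big)M\Big]+o(1)(s|U|+\sigma_e|z|).
\end{equation}
In particular $U\neq0$.

Introduce the positive elastic transport coefficients
\[
\mu=\int v_1v_2(-L_1)^{-1}(v_1v_2M)dv,\qquad
\mu'=\frac16\int v_1(|v|^2-5)(-L_1)^{-1}\big(v_1(|v|^2-5)M\big)dv .
\]
We combine heat conduction and the thermal relaxation in one variable by setting
\[
a=3\sigma_e+\mu's^2,\qquad b=2\sigma_e/a\in[0,\tfrac23],\qquad\zeta=\theta+bn .
\]
Then $a\zeta=3\sigma_ez+\mu's^2\theta$, so $\sigma_e|z|\le C(a|\zeta|+s^2|U|)$. Take the moments of the eigenvalue equation and use \eqref{loss}, \eqref{LPhi}, \eqref{flux} and \eqref{r}. By the rotation invariance of $L_1$, we obtain
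\begin{equation}\label{macro}
\left\{\begin{aligned}
&\lambda n+isu_1=0,\\
&\lambda u+is\big((1-b)n+\zeta\big)\mathbf e_1+\mu s^2\big(u+\tfrac13u_1\mathbf e_1\big)=o(1)(s^2|U|+sa|\zeta|),\\
&\lambda\zeta+is(\tfrac23+b)u_1+a\zeta=o(1)(s^2|U|+a|\zeta|)+O(\sigma_es|U|).
\end{aligned}\right.
\end{equation}
Multiply these equations by $(1-b)\bar n$, $\bar u$ and $\bar\zeta/(\frac23+b)$, add, and take real parts. The terms with $is$ drop out. Since $\sigma_es|U||\zeta|\le\sqrt{\sigma_e}(s^2|U|^2+a|\zeta|^2)$, we get
\begin{equation}\label{en}
E\re\lambda+\mu s^2|u|^2+\tfrac34a|\zeta|^2\le o(1)(s^2|U|^2+a|\zeta|^2),
\end{equation}
where $E=(1-b)|n|^2+|u|^2+|\zeta|^2/(\frac23+b)$ is uniformly comparable to $|U|^2$.

If $s=0$, then $\re\lambda\ge0$, and \eqref{en} forces $z=\zeta=0$. By \eqref{r}, $r=0$. Thus $h\in N_e$, which was excluded.

If $s>0$, multiply the equation for $u_1$ by $\bar n$ and use $|\lambda n|=s|u_1|$. This gives
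\[
\tfrac13|n|^2\le|u_1|^2+|\zeta||n|+o(1)|U|^2,
\]
so $|U|\le C(|u|+|\zeta|)$. As $a\ge\mu's^2$, \eqref{en} yields $\re\lambda\le-cs^2$ with $c$ independent of the index. This is a contradiction.
\end{proof}

From now on $e\in(e_0,1]$ is fixed in the operators $L_e$ and $B_e(\xi)$. We use $e=1$ for regime (F). For functions $h,h'$ with moments $U,U'$, define
\[
(h,h')_*=\begin{cases}n\bar n'+u\cdot\bar u'+\frac32\theta\bar\theta',&e=1,\\[1mm]
\frac13n\bar n'+u\cdot\bar u',&e<1.\end{cases}
\]
This form is rotation invariant and depends only on $\Psi h$ and $\Psi h'$. It is an inner product on $N_e$.

\begin{thm}\label{spec}
\begin{enumerate}
\item[(1)] For each $k\ge k_0$, $e^{tL_e}$ decays exponentially on $L^1_k\cap\ker\Psi$.
\item[(2)] Let $k=k_0$. There is $r_0>0$ such that, uniformly for $\re\lambda>0$ and $\xi\in\R^3$,
\[
(\lambda-B_e(\xi))^{-1}=1_{\{|\xi|\le r_0\}}\sum_{j=1}^{\dim N_e}\frac{\Pi_j(\xi)}{\lambda-\lambda_j(\xi)}+O(1)
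\]
in operator norm on $X$. The $\Pi_j$ are rank one eigenprojections, and
\[
\re\lambda_j(\xi)\le-d|\xi|^2,\qquad\Pi_j(\xi)=\Pi_j^0+O(|\xi|).
\]
Here $\Pi_j^0$ depends only on the direction of $\xi$, has range in $N_e$, and is symmetric for $(\cdot,\cdot)_*$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{gap}, the only spectral point of $L_e$ in $\re\lambda\ge0$ is $0$, and $\ker L_e=N_e$. This eigenvalue is semisimple, because $\Psi L_e=0$ and $\Psi$ is injective on $N_e$. Its Riesz projection $\Pi$ satisfies $\Psi\Pi=\Psi$. By Lemma \ref{res}(1), $L_e$ is a compact perturbation of the generator of an exponentially decaying semigroup. So $e^{tL_e}$ is quasi-compact, and (1) follows from \cite[Section V.3]{EN}.

By \eqref{flux}, $\Pi v_1\Pi$ is symmetric for $(\cdot,\cdot)_*$. The operator $B_e(s\mathbf e_1)$ commutes with the reflections in $v_2$ and $v_3$. On the part of $N_e$ that is even in both variables, the eigenvalues of $\Pi v_1\Pi$ are $0,\pm\sqrt{5/3}$ if $e=1$, and $\pm\sqrt{1/3}$ if $e<1$. The other two parity classes in $N_e$ have dimension one. Thus the eigenvalues are simple in each class.

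Multiplication by $v_1$ is $L_e$-bounded, so analytic perturbation theory applies \cite[II.2.3 and VII.1--2]{Ka}. The Riesz projection $\Pi(s)$ for the spectrum near $0$ is analytic in $s$. So is $s^{-1}B_e(s\mathbf e_1)\Pi(s)$, whose value at $s=0$ is $-i\Pi v_1\Pi$. By simplicity, $\Pi(s)$ is a sum of analytic rank one eigenprojections. At $s=0$ these are the orthogonal eigenprojections of $\Pi v_1\Pi$ on $N_e$, composed with $\Pi$. Lemma \ref{gap} gives the bound on $\re\lambda_j$. After a rotation, this proves (2) near $(\lambda,\xi)=(0,0)$.

For large $|\lambda|+|\xi|$, the resolvent is bounded by Lemma \ref{res}(2) and \eqref{fac}. On the remaining compact set with $\re\lambda\ge0$, it is bounded by Lemma \ref{gap} and continuity.
\end{proof}

We can now state the substitute for the entropy estimate. Let $\cL_ph=2Q(F_p,h)+\sigma\Delta h$.

\begin{thm}\label{key}
There are real symmetric positive definite matrices $\Sigma_p$, smooth in $p$, with the following property. Let $p$ lie in a compact set where $\rho,T>0$, and let $0<\re\lambda\le\lambda^*$. If $h\in L^1_{k_0+1}$ and $(\lambda+i\xi\cdot v-\cL_p)h=S\in L^1_{k_0}$, then
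\begin{equation}\label{K}
c\,(\re\lambda)\|h\|_{L^1_{k_0}}^2\le\re\big(\Sigma_p\Psi S\cdot\overline{\Psi h}\big)+C\|S\|_{L^1_{k_0}}^2 .
\end{equation}
The constants depend on the compact set and on $\lambda^*$, but not on $\lambda$ or $\xi$.
\end{thm}

\begin{proof}
First consider $(\lambda-B_e(\xi))h=S$, with $(S,h)_*$ as the form on the right. If $|\xi|>r_0$, then $\|h\|\le C\|S\|$ and the inequality is immediate.

If $|\xi|\le r_0$, then $h=\sum h_j+O(\|S\|)$, where $h_j=\Pi_jh$ and $(\lambda-\lambda_j)h_j=\Pi_jS$. For small $r_0$ we have $(h_j,h_j)_*\ge c\|h_j\|^2$. The symmetry of $\Pi_j^0$ and the identity $\Pi_jh_j=h_j$ give
\[
c(\re\lambda+d|\xi|^2)\|h_j\|^2\le\re(\Pi_jS,h_j)_*\le\re(S,h_j)_*+C|\xi|\,\|S\|\,\|h_j\| .
\]
By Young's inequality, the last term is absorbed by the damping $d|\xi|^2$, at the cost of $C\|S\|^2$. Summing over $j$ proves the claim.

For general $p$, let $\mathcal T_ph(v)=T^{3/2}h(u+\sqrt Tv)$, where $u$ is now the velocity in $p$. In both regimes $\mathcal T_p\cL_p=\rho\sqrt T\,L_e\mathcal T_p$. We apply the first step to $\mathcal T_ph$, with $(\lambda+i\xi\cdot u)/(\rho\sqrt T)$ and $\xi/\rho$ in place of $\lambda$ and $\xi$. This gives \eqref{K}, with $\Sigma_p$ defined by $\Sigma_p\Psi S\cdot\overline{\Psi h}=(\mathcal T_pS,\mathcal T_ph)_*$.
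\end{proof}

\section{Stability of the linearized flow}\label{s3}

In this section we estimate the solutions of
\begin{equation}\label{lin}
\eps(\pt_t+v\cdot\nabla_x)h=\sigma\Delta_vh+2Q_e(F,h)+S,\qquad t\ge t_0,
\end{equation}
for a given real function $F(t,x,v)$. Here $e$ is again the coefficient in \eqref{B}.

First replace $2Q_e(F,h)$ by $-\nu h$, where $\nu_0\jv\le\nu(t,x,v)\le C\jv$. The solution is then given by characteristics if $\sigma=0$, and by the Feynman-Kac formula if $\sigma>0$. The velocity paths do not depend on $x$. Hence, pointwise in $v$,
\begin{equation}\label{dom}
\|h(t)\|_{L^2_x}\le P_{(t-t_0)/\eps}\|h(t_0)\|_{L^2_x}+\frac1\eps\int_{t_0}^tP_{(t-t')/\eps}\|S(t')\|_{L^2_x}dt' .
\end{equation}
Solutions of \eqref{lin} are understood through the corresponding Duhamel formula.

\begin{lem}\label{crude}
Suppose that $\int F\,dv\ge\nu_0$. Suppose also that $\bar F(t)=\sup_x|F(t)|$ is bounded in $L^1_{k+1}$, with $10\|\bar F(t)\|_{L^1}\le k\nu_0$. Then \eqref{lin} is well posed in $C_tX(L^2_x)\cap L^1_tY(L^2_x)$ on bounded intervals, and
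\begin{equation}\label{E1}
\eps\|h(t)\|_{X(L^2_x)}+\frac38\nu_0\int_{t_0}^t\|h\|_{Y(L^2_x)}\le\eps\|h(t_0)\|_{X(L^2_x)}+\int_{t_0}^t\big(\|S\|_{X(L^2_x)}+C_1\|h\|_{X(L^2_x)}\big),
\end{equation}
where $C_1=C(1+\sup_t\|\bar F(t)\|_{L^1_{k+1}})$.
\end{lem}

\begin{proof}
We have $\nu_F\ge|v|\int F\,dv-\|F\|_{L^1_1}$. Thus $\nu=\nu_F+C'$ is at least $\nu_0\jv$ for some $C'\le C_1$. By Lemma \ref{kernel}(1),
\[
\|K_Fh+C'h\|_{X(L^2_x)}\le\tfrac12\nu_0\|h\|_{Y(L^2_x)}+C_1\|h\|_{X(L^2_x)} .
\]
By \eqref{dom} and \eqref{Pt}, the Picard iteration converges on short intervals of a fixed length, and \eqref{E1} holds.
\end{proof}

This lemma allows the growth $e^{C_1t/\eps}$, which we now rule out near a local equilibrium. Let $p$ be Lipschitz on $[0,t_1]\times\T^3$ with $\rho,T>0$. Choose $\nu_0$ and $k$ such that
\begin{equation}\label{choice}
\nu_{F_p}\ge2\nu_0\jv,\qquad k\ge k_0+1,\qquad k\nu_0\ge20\big\|\sup_{t,x}F_p\big\|_{L^1}.
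\end{equation}
The first condition implies $\rho\ge2\nu_0$. Let $t_0\in[0,t_1]$, and assume that on $[t_0,t_1]$
\begin{equation}\label{FW}
F=F_{p(t,x)}+\eps W,\qquad|W|\le C\jv^{-k-5}.
\end{equation}
Outside $[t_0,t_1]$, we continue $p$ as a constant in time and put $W=0$. Let $A=A_{F_{p(t,x)}}$ be given by Lemma \ref{split}, and let $\cH=L^2(\R_t\times\T^3_x)$. For small $\eps$, and for $E=L^2_x$ or $E=\cH$, we have $\nu_F\ge\nu_0\jv$ and
\begin{equation}\label{KA}
\|(K_F-A)h\|_{X(E)}\le\tfrac12\nu_0\|h\|_{Y(E)},\qquad\|Ah\|_{X(E)}\le C\sum_j\|\ell_j(h)\|_E .
\end{equation}

\begin{lem}\label{st}
Assume \eqref{choice} and \eqref{FW}. There is $\Lambda>0$ such that the following holds for small $\eps$ and $\delta=\Lambda\eps$. For each $S\in X(\cH)$ vanishing for $t<t_0$, the equation
\begin{equation}\label{damp}
\eps(\pt_t+v\cdot\nabla_x)h+\delta h-\sigma\Delta_vh-2Q_e(F,h)=S
\end{equation}
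has a solution that vanishes for $t\le t_0$ and satisfies $\|h\|_{Y(\cH)}\le C\eps^{-1}\|S\|_{X(\cH)}$.
\end{lem}

\begin{proof}
We abbreviate $\|h\|=\|h\|_{Y(\cH)}$ and $\|S\|=\|S\|_{X(\cH)}$. Let $h\in Y(\cH)$ be a solution for some $\delta>0$.

\emph{Step 1: reduction to finitely many moments.} Use \eqref{dom} with $e^{-\delta t}P_t$ in place of $P_t$, and take the $L^2_t$ norm at fixed $v$. By Minkowski's inequality and \eqref{Pt},
\[
\delta\|h\|_{X(\cH)}+\tfrac78\nu_0\|h\|\le\|K_Fh+S\|_{X(\cH)} .
\]
With \eqref{KA}, this gives
\begin{equation}\label{mom}
\|h\|\le C\sum_j\|\ell_j(h)\|_\cH+C\|S\| .
\end{equation}
The same bounds show that \eqref{damp} is solvable by iteration when $\delta$ equals a large constant $\lambda^*$, independent of $\eps$. Below we assume $\delta\le\lambda^*$.

\emph{Step 2: freezing the coefficients.} Write $z=(t,x)$. We have
\[
2Q_e(F,h)=2Q(F_{p(z)},h)+\eps\mathcal Rh,\qquad\mathcal Rh=2\Gamma(F_{p(z)},h)+2Q_e(W,h).
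\]
By Lemma \ref{kernel}, $\|\mathcal Rh\|_{L^1_{k_0}\cH}\le C\|h\|_{L^1_{k_0+2}\cH}\le C\|h\|$.

Take a real $\chi\in C_c^\infty(\R^4)$ with $\int\chi^2=1$. For $y\in\R\times\T^3$, put $\chi_y(z)=\eps^{-1}\chi((z-y)/\sqrt\eps)$. Then
\begin{equation}\label{chi}
\int\chi_y^2dy=1,\qquad\int\chi_y\nabla_z\chi_ydy=0,\qquad\int|\nabla_z\chi_y|^2dy\le\frac C\eps .
\end{equation}
The function $h_y=\chi_yh$ solves $(\eps\pt_t+\eps v\cdot\nabla_x+\delta-\cL_{p(y)})h_y=S_y$, where $S_y$ is the sum of
\begin{gather*}
S_y^1=\chi_y(S+\eps\mathcal Rh),\qquad S_y^2=\eps(\pt_t\chi_y+v\cdot\nabla_x\chi_y)h,\\
S_y^3=2\chi_yQ(F_{p(z)}-F_{p(y)},h).
\end{gather*}
On the support of $\chi_y$ we have $|p(z)-p(y)|\le C\sqrt\eps$. Hence \eqref{chi} gives
\begin{equation}\label{Sy}
\|S_y\|_{L^1_{k_0}L^2_{y,z}}\le C(\|S\|+\sqrt\eps\|h\|).
\end{equation}

\emph{Step 3: the resolvent inequality.} Take the Fourier transform in $z$, with dual variables $(\tau,\xi)$. Apply \eqref{K} with spectral parameter $\delta+i\eps\tau$ and frequency $\eps\xi$, and integrate in $(y,\tau,\xi)$. We use Plancherel's theorem for the moments $\ell_j$ and $\Psi$. For the last term of \eqref{K} we use
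\[
\|\hat S_y\|_{L^2_{y,\tau,\xi}(L^1_{k_0})}\le\|\hat S_y\|_{L^1_{k_0}L^2_{y,\tau,\xi}}=\|S_y\|_{L^1_{k_0}L^2_{y,z}} .
\]
By \eqref{Sy}, the result is
\[
c\,\delta\sum_j\|\ell_j(h)\|_\cH^2\le\re(I_1+I_2+I_3)+C(\|S\|^2+\eps\|h\|^2),
\]
where $I_l=\iint\Sigma_{p(y)}\Psi S^l_y\cdot\overline{\Psi h_y}\,dz\,dy$.

Clearly $|I_1|\le C(\|S\|+\eps\|h\|)\|h\|$. Since $\Psi Q=0$, we have $I_3=0$. In $I_2$ we integrate in $y$ first. By \eqref{chi},
\[
\int\chi_y\nabla_z\chi_y\,\Sigma_{p(y)}dy=\int\chi_y\nabla_z\chi_y\,(\Sigma_{p(y)}-\Sigma_{p(z)})dy=O(1),
\]
so $|I_2|\le C\eps\|h\|^2$. Together with \eqref{mom}, these bounds give
\[
\delta\|h\|^2\le C_2\big(\eps\|h\|^2+\|S\|\|h\|+\|S\|^2\big).
\]
With $\Lambda=2C_2$, we obtain $\|h\|\le C\eps^{-1}\|S\|$ for all $\delta\in[\Lambda\eps,\lambda^*]$.

Equation \eqref{damp} is solvable for $\delta=\lambda^*$. By this a priori bound, a Neumann series lets us lower $\delta$ in steps of size $\eps/(2C)$ until we reach $\Lambda\eps$.
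\end{proof}

On a time interval $I$, set
\[
[h]_{N,I}=\sup_I\|h\|_{X(H^N_x)}+\int_I\|h\|_{Y(H^N_x)}dt .
\]

\begin{thm}\label{stab}
Assume \eqref{choice} and \eqref{FW}. For small $\eps$, the solution of \eqref{lin} satisfies
\[
[h]_{0,[t_0,t_1]}\le C\eps^{-3}\mathcal D,\qquad\mathcal D=\|h(t_0)\|_{X(L^2_x)}+\int_{t_0}^{t_1}\|S\|_{X(L^2_x)}dt .
\]
\end{thm}

\begin{proof}
Consider \eqref{lin} with $K_F$ replaced by $K_F-A$. By \eqref{KA}, this modified problem satisfies \eqref{E1} with $C_1=0$. Its solution $h^0$ with the given data thus satisfies $\sup_t\|h^0\|_{X(L^2_x)}\le\eps^{-1}\mathcal D$.

The difference $h-h^0$ solves \eqref{lin} with zero initial value and source $Ah^0$. Restricted to $[t_0,t_1]$, this source has $X(\cH)$ norm at most $C\eps^{-1}\mathcal D$. We apply Lemma \ref{st} to $e^{-\Lambda t}(h-h^0)$, using the uniqueness in Lemma \ref{crude}. This gives
\[
\sum_j\|\ell_j(h)\|_{L^2([t_0,t_1]\times\T^3)}\le C\eps^{-2}\mathcal D .
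\]
Finally, $h$ solves the modified problem with source $S+Ah$, and \eqref{E1} with $C_1=0$ gives the claim.
\end{proof}

\section{Euler limit}\label{s4}

Let $f_0$ and $p$ be as in Theorem \ref{thmF} or \ref{thmH}. Let $g$ solve \eqref{hom}, and put $g_0=g-F_{p_0}$. Denote by $\cE$ the class of functions $h(\tau,x,v)$ such that, for all $\alpha,\alpha',l$,
\[
|\pt_x^\alpha\pt_v^{\alpha'}h|\le Ce^{-c\tau}\jv^{-l},
\]
with constants that may depend on $\alpha,\alpha',l$. We first estimate the initial layer.

\begin{lem}\label{layer}
\begin{enumerate}
\item[(1)] $g_0\in\cE$.
\item[(2)] Let $S\in\cE$ and $h(0)\in C^\infty(\T^3;\cS)$ satisfy $\Psi h(0)+\int_0^\infty\Psi S\,d\tau=0$. Then the solution of $\pt_\tau h=2Q(g,h)+\sigma\Delta_vh+S$ belongs to $\cE$.
\item[(3)] $\cL_{p(t,x)}$ has a continuous inverse on $C^\infty([0,t_1]\times\T^3;\cS\cap\ker\Psi)$.
\end{enumerate}
\end{lem}

\begin{proof}
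In (2) we have $\Psi h=-\int_\tau^\infty\Psi S$. Subtracting from $h$ a combination of fixed Schwartz functions with these moments, we may assume $\Psi h(0)=0$ and $\Psi S=0$.

Fix $x$, a large $k$ and a small $c>0$. We claim that
\begin{equation}\label{Z}
\sup_\tau e^{c\tau}\|h\|_{L^1_k}+\int_0^\infty e^{c\tau}\|h\|_{L^1_{k+1}}d\tau\le C\Big(\|h(0)\|_{L^1_k}+\int_0^\infty e^{c\tau}\|S\|_{L^1_k}d\tau\Big).
\end{equation}
We use Lemma \ref{crude} with $\eps=1$, for functions independent of $x$. Suppose first that $g$ is replaced by $F_{p_0(x)}$. Then Theorem \ref{spec}(1) bounds $\int e^{c\tau}\|h\|_{L^1_k}d\tau$, and \eqref{E1} applied to $e^{c\tau}h$ gives \eqref{Z}. Since $f_0$ relaxes, the operator $Q(g_0,\cdot):L^1_{k+1}\to L^1_k$ is a small perturbation for $\tau\ge\tau_0$, if $\tau_0$ is large. On $[0,\tau_0]$ we use \eqref{E1} and Gronwall's inequality. This proves \eqref{Z}.

The function $g_0$ solves
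\begin{equation}\label{g0}
\pt_\tau g_0-\sigma\Delta_vg_0-2Q(F_{p_0},g_0)-Q(g_0,g_0)=0,\qquad g_0(0)=f_0-F_{p_0}.
\end{equation}
The same perturbation argument shows that the left side of \eqref{Z} is finite for $g_0$.

Let $\mathcal Z$ be the Banach space of continuous $h$ with $\Psi h=0$ for which the left side of \eqref{Z} and $\int e^{c\tau}\|(\pt_\tau-\sigma\Delta_v)h\|_{L^1_k}d\tau$ are finite. By \eqref{bil}, \eqref{g0} is a smooth equation on $\mathcal Z$. By \eqref{Z}, its linearization is an isomorphism. Replace $f_0(x,v)$ and $F_{p_0(x)}(v)$ by their translates $v\mapsto v+a$. These depend smoothly on $(x,a)$ in $L^1_{k+1}$, and their difference stays in $\ker\Psi$. The implicit function theorem gives a smooth local family of solutions in $\mathcal Z$. This family coincides with $g_0(\tau,x,v+a)$, by Lemma \ref{crude} applied to the difference with exponent $k-1$.

Derivatives in $a$ are derivatives in $v$. Since $k$ is arbitrary and $\T^3$ is compact, Sobolev's inequality gives (1). The inverse of the linearization also depends smoothly on $(x,a)$, which gives (2).

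By Theorem \ref{spec}(1), $\cL_p$ is invertible on every $L^1_k\cap\ker\Psi$ with $k\ge k_0$. It has a fixed domain and depends smoothly on $p$. A translation in $v$ only changes the velocity in $p$. So (3) follows in the same way.
\end{proof}

\begin{lem}\label{app}
For every integer $K\ge1$ there is a function
\[
f^a=F_{p(t,x)}+g_0(t/\eps)+\eps W^a,\qquad f^a(0)=f_0,
\]
that solves \eqref{B2} up to an error $\eps^{K+1}R^a$. Both $W^a$ and $R^a$ are bounded in $C^\infty(\T^3;\cS)$, uniformly for $t\in[0,t_1]$ and small $\eps$.
\end{lem}

\begin{proof}
We take $f^a=\sum_{j=0}^K\eps^j\big(F_j(t)+g_j(t/\eps)\big)$ with $F_0=F_p$. We do not expand $\Gamma$ in $\eps$. The terms with $j\ge1$ may thus depend on $\eps$, but all their bounds are uniform. For $j\ge1$ we require
\begin{equation}\label{outer}
\cL_pF_j=(\pt_t+v\cdot\nabla_x)F_{j-1}-\sum_{i+l=j-1}\Gamma(F_i,F_l)-\sum_{\substack{i+l=j\\ i,l\ge1}}Q(F_i,F_l).
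\end{equation}
Let $\tilde F_j(\tau)=\sum_{i+l=j}\tau^l\pt_t^lF_i(0)/l!$. We also require $g_j(0)=-F_j(0)$ and
\[
\pt_\tau g_j+v\cdot\nabla_xg_{j-1}=\sigma\Delta_vg_j+\sum_{i+l=j}Q(2\tilde F_i+g_i,g_l)+\sum_{i+l=j-1}\Gamma(2\tilde F_i+g_i,g_l).
\]
The last equation has the form $\pt_\tau g_j=2Q(g,g_j)+\sigma\Delta_vg_j+S_j$. Each term of $S_j$ contains some $g_l$ with $l<j$. Since $\Psi Q=0$, $\Psi S_j$ involves only terms of index less than $j$.

We argue by induction on $j$. Suppose that the terms of lower index are known and that the right side of \eqref{outer} lies in $\ker\Psi$. For $j=1$ this condition is the Euler system. By Lemma \ref{layer}(3), \eqref{outer} determines $F_j$ up to an element of $\ker\cL_p$, which is fixed by $\Psi F_j$. The solvability condition at the next order is
\[
\Psi\Big[(\pt_t+v\cdot\nabla_x)F_j-\sum_{i+l=j}\Gamma(F_i,F_l)\Big]=0 .
\]
This is a linear first order system for $\Psi F_j$ with smooth coefficients and source. It is symmetrized by $\Sigma_p$, because each $\Pi v_i\Pi$ is symmetric for $(\cdot,\cdot)_*$. We solve it on $[0,t_1]$ with $\Psi F_j(0)=\int_0^\infty\Psi S_j\,d\tau$. Lemma \ref{layer}(2) then gives $g_j\in\cE$, which closes the induction.

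Now insert $f^a$ in \eqref{B2}. In every product of $F_i(\eps\tau)$ with a layer term, expand $F_i$ by Taylor's formula. All orders up to $\eps^K$ cancel. The powers of $\tau$ in the remainder are absorbed by the exponential decay of the $g_l$.
\end{proof}

\begin{proof}[\underline{\bf Proof of Theorems \ref{thmF} and \ref{thmH}}]
Take $e_0$ from Lemma \ref{gap}. Choose $\nu_0$ and $k$ as in \eqref{choice}, with $\sup F_p$ replaced by $\sup F_p+\sup|g_0|$. This choice does not depend on $K$. Write $[h]_N=[h]_{N,[0,t_1]}$.

\emph{Linear estimate.} Consider \eqref{lin} with $F=f^a$ and $h(0)=0$. Since $\int f^adv=\rho+O(\eps)$, Lemma \ref{crude} applies for small $\eps$, with $C_1$ independent of $K$. Let $c_1>0$ be such that $|g_0|\le Ce^{-c_1\tau}\jv^{-k-5}$, and put $t_0=c_1^{-1}\eps\ln(1/\eps)$.

On $[0,t_0]$, Gronwall's inequality in \eqref{E1} costs only the factor $e^{C_1t_0/\eps}=\eps^{-C_1/c_1}$. On $[t_0,t_1]$, $f^a$ has the form \eqref{FW}, so Theorem \ref{stab} applies. Hence
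\[
[h]_0\le C\eps^{-4-C_1/c_1}\int_0^{t_1}\|S\|_{X(L^2_x)}dt .
\]
Differentiating \eqref{lin} in $x$ produces the additional sources $Q_e(\pt_x^{\alpha-\alpha'}f^a,\pt_x^{\alpha'}h)$ with $\alpha'<\alpha$. Their norms in $L^1_tX(L^2_x)$ are at most $C[h]_{|\alpha|-1}$. By induction on $|\alpha|$, there is an integer $L\ge1$, \emph{independent of $K$}, such that for small $\eps$
\begin{equation}\label{final}
[h]_N\le C_K\eps^{-L}\int_0^{t_1}\|S\|_{X(H^N_x)}dt .
\end{equation}

\emph{Existence and convergence.} Take $K=2L+1$. The function $f_\eps=f^a+h$ solves \eqref{B} if and only if $h(0)=0$ and $h$ solves \eqref{lin} with
\[
F=f^a,\qquad S=Q_e(h,h)-\eps^{K+1}R^a .
\]
By \eqref{bil}, $\int_0^{t_1}\|Q_e(h,h')\|_{X(H^N_x)}dt\le C[h]_N[h']_N$. By \eqref{final}, the corresponding map sends the ball $[h]_N\le\eps^{L+1}$ into the ball of radius $C\eps^{L+2}$, with Lipschitz constant $C\eps$. It therefore has a unique fixed point in this ball. For any other solution in the stated class, $[h]_{N,[0,t]}$ is continuous in $t$ and vanishes at $t=0$. The same estimate on $[0,t]$ keeps it in the ball, which proves uniqueness. Finally,
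\[
f_\eps-F_p=g_0(t/\eps)+\eps W^a+h,
\]
so \eqref{rate} follows from Lemmas \ref{layer} and \ref{app}. If $f_0=F_{p_0}$, then $g_0=0$.

\emph{Nonnegativity.} Let $f=f_\eps$ and $f_-=\max\{-f,0\}$. By Kato's inequality and the positivity of the gain operator,
\[
\eps(\pt_t+v\cdot\nabla_x)f_--\sigma\Delta_vf_-+\nu_ff_-\le\int\kappa^+_{|f|}(v_*,v)f_-(v_*)dv_* .
\]
For small $\eps$ we have $\nu_f\ge\nu_0\jv-C$ and $10\|f\|_{L^1_v}\le k\nu_0$ at every $(t,x)$. Integrate against $m$ and use Lemma \ref{kernel}(1). The terms with the weight $\jv m$ have a negative sum, so
\[
\eps\frac d{dt}\iint f_-m\,dx\,dv\le C\big(1+\|f\|_{Y(H^N_x)}\big)\iint f_-m\,dx\,dv .
\]
The coefficient is integrable in time and $f_-(0)=0$. Hence $f_\eps\ge0$, and both theorems are proved.
\end{proof}

\end{document}
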